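# Partial and Eventual Regularity for the Septic Defocusing Wave Equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the defocusing wave equation in three space dimensions with an energy supercritical power $5<p<8$, a range that contains the septic equation $p=7$. The data are smooth and compactly supported, of any size and without symmetry. We prove that the global weak solutions obtained by truncating the nonlinearity are continuous outside a compact set of Hausdorff dimension at most $1+\frac{p-5}{p-1}$. They are bounded after a finite time, and they scatter. The proof rests on an $\varepsilon$-regularity theorem, which we derive from an interaction estimate in tubes around light rays.

**Keywords.** Supercritical wave equation, weak solutions, partial regularity, scattering.

**Mathematics Subject Classification.** 35L71, 35B65, 35B40.

## 1. Introduction

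This work concerns the Cauchy problem
$$
\partial_t^2u-\Delta u+|u|^{p-1}u=0\quad\text{in }(0,\infty)\times\mathbb R^3,\qquad (u,\partial_tu)|_{t=0}=(u_0,u_1)\in C_c^\infty(\mathbb R^3)^2. \tag{W}
$$
We denote the energy of the data by $E$ and set
$$
\alpha=\frac{p-5}{p-1},\qquad \beta=\frac2{p-1}.
$$
The scaling $u\mapsto r^\beta u(rt,rx)$ multiplies the energy by $r^{-\alpha}$, so the problem is supercritical for $p>5$. The standard model is $p=7$, the first supercritical power for which the nonlinearity is a polynomial.

Global regularity is due to Jörgens [9] for $p<5$, and to Struwe [23] and Grillakis [8] for $p=5$. For $p>5$, global weak solutions were constructed by Segal [18] and Strauss [22], but regularity has been established only under additional hypotheses. Kenig and Merle [10] and Killip and Visan [11] assume a bound on the critical Sobolev norm. Special classes of large data are treated in [13, 7], and logarithmically supercritical nonlinearities in [24, 17]. Colombo and Haffter [4] allow $p=5+\delta$, where $\delta$ depends on the size of the data. In the other direction, Tao [25] found defocusing systems that blow up for every $p>5$. Blowup for scalar equations has since been proved for certain dimensions and powers [20, 21, 1].

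For the Navier–Stokes equations, two unconditional statements hold despite supercriticality. Weak solutions become regular after a finite time (Leray [14]), and their singular set is small (Caffarelli, Kohn and Nirenberg [2]). To our knowledge, neither has an analogue for (W) in the literature. The parabolic proofs use dissipation and smoothing. The wave equation has neither, so a singularity might emit rough waves that go on producing new singularities.

Our main result, Theorem 4.3, gives both statements for $5<p<8$. For $p=7$, the solution is continuous outside a compact set of finite $\mathcal H^{4/3}$ measure, and every time slice of that set has finite $\mathcal H^{1/3}$ measure. For large times the solution is $O(t^{-1/3})$, and it scatters. We do not show that the singular set is empty or that weak solutions are unique, and the range $p\ge8$ remains open.

The idea is to show that, where the scaled energy is small, collisions between waves are too sparse in time to sustain a singularity. We count collisions with an interaction Morawetz functional. Such functionals go back to [3]. We use the one-dimensional div-curl form found in Planchon and Vega [16], Lindblad and Tao [15], and Wang and Zhou [26]; see also Serre [19]. The closest uses of Morawetz estimates for three-dimensional waves are the interaction estimate of Dodson [5] and the transverse estimate along a light ray in [6].

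A heuristic explains the geometry we use. Suppose a beam of unit energy is crossed by other waves at a unit rate. Every Lorentz image of a ball of radius $r$ on the beam then contains rest energy at least of order $r^{1/3}$. Regularity requires less than $r^\alpha$, and $\alpha\ge1/3$ precisely when $p\ge7$. We therefore localize in tubes of variable length around light rays, and weight longitudinal and transverse energy differently.

Section 2 fixes notation and recalls the weak solutions. Section 3 proves the central estimate, Theorem 3.7, which covers a tube by thinner tubes at a logarithmic loss. In Section 4 we iterate this estimate and derive the regularity results. One linear estimate is proved in the appendix.

## 2. Preliminary

Throughout, $5<p<8$. Implicit constants depend only on $p$ and on fixed cutoff functions. We write $\Box=\partial_t^2-\Delta$ and $\partial=(\partial_t,\nabla)$. Euclidean balls are denoted by $\mathbb B_r$, and $X_t$ is the time slice of a set $X\subset\mathbb R^{1+3}$. For the backward light cone $C$ with vertex $(t,x)$ we put
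$$
\int_{C\cap X}g=\int_{\mathbb R^3}(1_Xg)(t-|x-x'|,x')\,dx'.
$$
All a priori estimates are proved in the following class.

**Assumption 2.1.** The potential $F\in C^2(\mathbb R)$ is even and positive away from $0$, and $f=F'$ satisfies
$$
4F(s)\le sf(s)\le(p+1)F(s)\le|s|^{p+1}.
$$
The function $u\in C^2(\mathbb R^{1+3})$ solves $\Box u+f(u)=0$.

This class is invariant under $u\mapsto r^\beta u(z_0+r\,\cdot)$, $F\mapsto r^{2+2\beta}F(r^{-\beta}\,\cdot)$. For $\lambda\ge1$ we have $\lambda^4F(s)\le F(\lambda s)\le\lambda^{p+1}F(s)$. Moreover,
$$
|f|\lesssim F^{p/(p+1)},\qquad |f(s)h|\lesssim F(h)\ \text{ if }|s|\le(p+1)|h|, \tag{2.1}
$$
and $F$ is comparable to the convex function $\int_0^{|s|}F(\tau)\,d\tau/\tau$.

Let $e=\frac12|\partial u|^2+F(u)$ and $P=-u_t\nabla u$, so that $\partial_te+\operatorname{div}P=0$. For a unit vector $\omega$ we set
$$
e_\omega=e-P\cdot\omega=\tfrac12|\nabla u+\omega u_t|^2+F(u).
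$$
Since $|P|\le e$, we have $|P-\omega e|^2\le2e\,e_\omega$. The conservation law gives the usual bounds
$$
\int_{\mathbb B_r(x)}e(t)\le\int_{\mathbb B_{r+|t-s|}(x)}e(s),\qquad
\int_{C\cap\{|x-x'|\le r\}}F(u)\le\int_{\mathbb B_r(x)}e(t-r). \tag{2.2}
$$

Weak solutions of (W) are obtained by truncation, following Strauss [22]. Fix a smooth function $q:[0,\infty)\to[4,p+1]$ with $q=p+1$ on $[0,1]$ and $q=4$ on $[2,\infty)$. Define $F_k$ by
$$
F_k(s)=\frac{|s|^{p+1}}{p+1}\ \text{ for }|s|\le k,\qquad sF_k'(s)=q(|s|/k)F_k(s).
$$
The nonlinearity $f_k=F_k'$ is cubic at infinity. Hence the truncated problem has a global classical solution $u^k$ [9]. It satisfies Assumption 2.1 and has energy at most $E$. For $t>0$, Kirchhoff's formula reads
$$
u^k(t,x)=u_{\rm lin}(t,x)-\frac1{4\pi}\int_{C\cap\{|x-x'|\le t\}}\frac{f_k(u^k)}{|x-x'|}, \tag{2.3}
$$
where the free solution satisfies $\|u_{\rm lin}(t)\|_\infty=O((1+t)^{-1})$.

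A subsequence of $(u^k)$ converges almost everywhere and weakly in $H^1_{\rm loc}$. By (2.1), $f_k(u^k)$ converges in $L^1_{\rm loc}$. The limit solves (W) in distributions and has energy at most $E$. We call any such limit a *Strauss solution*. It equals the classical solution as long as the latter exists.

## 3. Discussion of the Energy in Null Tubes

### 3.1. Tubes

A *tube* with centre $(t_B,x_B)$, unit direction $\omega$, radius $K$ and length $\ell\ge K$ is a set
$$
B=\{|t-t_B|\le\ell,\ |x-x_B-\omega(t-t_B)|\le K\}.
$$
Its dilate about the centre by the factor $a$ is $aB$. We define
$$
\mathcal N(B)=\int_{20B}\Big(\frac e{\ell^2}+\frac{e_\omega}{K^2}\Big),\qquad
\mathcal M(B)=K\ell\,\mathcal N(B)^2,\qquad
\mu_B(t)=\int_{(2B)_t}e\int_{(2B)_t}e_\omega .
$$

**Lemma 3.1.** For every tube $B$ and every backward cone $C$,
$$
\sup_t\int_{(10B)_t}e+\int_{C\cap B}F(u)\lesssim\ell\,\mathcal N(B),\qquad \int\mu_B\,dt\lesssim K\mathcal M(B). \tag{3.1}
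$$
If $A>0$ and $K^2F(A)\ge A^2$, then
$$
\int_{C\cap B\cap\{a\le t\le b\}}1_{\{|u|\ge A\}}\lesssim A^{-4}\int_{a-K}^{b+K}\mu_B\,dt. \tag{3.2}
$$

*Proof.* Take $\chi=1$ on $10B$, supported in $12B$, with $|(\partial_t+\omega\cdot\nabla)\chi|\lesssim1/\ell$ and $|\nabla\chi|\lesssim1/K$. The divergence of $\chi\,(e,P)$ is bounded by a multiple of $e/\ell+\sqrt{e\,e_\omega}/K$, whose integral is $O(\ell\mathcal N(B))$. Integration over a half-space and over the solid cone gives the first bound in (3.1). The second bound follows from it.

For (3.2), take instead $\chi=1$ on $B\cap\{a\le t\le b\}$, supported in $2B\cap\{a-K\le t\le b+K\}$, with $|\partial\chi|\lesssim1/K$. Let $g=\chi\min\{(|u|-A/2)_+,A/2\}$. Where $|u|\ge A/2$ we have $A^2/K^2\lesssim F(u)$. Choosing coordinates with $\omega=(0,0,1)$, we obtain at each time
$$
\|\partial_1g\|_2^2+\|\partial_2g\|_2^2\lesssim\int_{(2B)_t}e_\omega,\qquad \|\partial g\|_2^2\lesssim\int_{(2B)_t}e .
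$$
Sobolev's inequality in the product form $\|g\|_6^3\lesssim\prod_{j=1}^3\|\partial_jg\|_2$ gives $\int g^3|g_t|\,dx\lesssim\mu_B(t)$. Since $\int_Cg^4\le4\iint g^3|g_t|$, the claim follows. ∎

The same proof bounds the energy of a free wave, using only its norm on $12B$.

### 3.2. Removal of the long waves

For the rest of Section 3 we fix a tube $B$ with centre $0$, direction $\omega=(0,0,1)$, radius $1$ and length $G\ge1$. We write $Q_a=aB$ and $\mathcal N=\mathcal N(B)$, and assume
$$
0<\theta\le\theta_0,\qquad \mathcal L:=\log(G/\theta)\le\theta^{-1},\qquad \mathcal N\le\theta^{30}. \tag{3.3}
$$
Here $\theta_0$ is a small constant depending on $p$. Theorem 3.7 is trivial if $\mathcal N=0$, so we take $\mathcal N>0$.

We use the coordinates $z=(t,y)$ with $y=x-\omega t$. The time derivative at fixed $y$ is $\partial_+=\partial_t+\partial_3$, while a subscript $t$ on a function still denotes the derivative at fixed $x$. With $Z=(\partial_+,\partial_1,\partial_2,G^{-1}\partial_3)$, we have
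$$
\Box=\partial_+^2-2\partial_+\partial_3-\partial_1^2-\partial_2^2,\qquad
\mathcal N\approx\int_{Q_{20}}|Zu|^2+F(u).
$$
For a smooth function $\psi$ supported in the unit ball of $\mathbb R^4$, and for $X\ge0$, we set
$$
\psi^{(\vartheta)}(t,y)=\frac G{\vartheta^4}\,\psi\Big(\frac t\vartheta,\frac{y_1}\vartheta,\frac{y_2}\vartheta,\frac{Gy_3}\vartheta\Big),\qquad
[X]_r=\int\sup_{y_0}\int_{|y-y_0|\le r}1_{Q_{10}}X\,dy\,dt .
$$
The next lemma is a localized form of the improved Strichartz estimate of Klainerman and Tataru [12]. Its proof is in the appendix.

**Lemma 3.2.** Let $\Box g=0$ in $Q_{18}$, $\theta^3\le\vartheta\le1$ and $r\ge\theta$. Then
$$
\big[|\psi^{(\vartheta)}*g|^2\big]_r\lesssim\frac{r^2}\vartheta\mathcal L^3\|g\|_{L^2(Q_{18})}^2,\qquad
\|\psi^{(\vartheta)}*g\|_{L^\infty(Q_{16})}\lesssim\vartheta^{-3/2}\mathcal L\,\|g\|_{L^2(Q_{18})}.
$$

From now on, scales $\vartheta$ belong to $\{2^j\theta:j\in\mathbb Z\}$. We fix the scale $\vartheta_*\in(\theta^2/2,\theta^2]$ and a bump function $\varphi\ge0$ of integral one. Let $\mathcal E$ be the forward fundamental solution of $\Box$, and put
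$$
w=-\mathcal E*(1_{Q_{20}}f(u)),\qquad U=\varphi^{(\vartheta_*)}*(u-w),\qquad h_\vartheta=\varphi^{(\vartheta)}*U .
$$
Then $\Box U=0$ in $Q_{19}$.

A *wave of scale $\vartheta$* is a function $\vartheta\,\psi^{(\vartheta)}*Z_jU$. Only finitely many fixed $\psi$ will occur. A test function of mean zero is a divergence, so $h_{\vartheta/2}-h_\vartheta$ is a sum of four waves of scale $\vartheta$.

**Lemma 3.3.** Let $\theta\le\vartheta\le1$, $h=h_\vartheta$ and $v=u-h$. Let $g$ be a wave of scale $\vartheta$. Then, for $r\ge\vartheta$,
$$
\int_{Q_{10}}|Zv|^2+|Zh|^2+|Zg|^2+\frac{v^2+g^2}{\vartheta^2}+F(h)\lesssim\mathcal N, \tag{3.4}
$$
$$
\sup_t\int_{(Q_{10})_t}|\partial v|^2+|\partial h|^2+|\partial g|^2+F(u)\lesssim G\mathcal N, \tag{3.5}
$$
$$
\big[|Zh|^2+|Zg|^2\big]_\vartheta\lesssim\vartheta\mathcal L^3\mathcal N,\qquad
[v^2+g^2]_r\lesssim r^2\vartheta\mathcal L^3\mathcal N,\qquad [F(h)]_r\lesssim r^2\mathcal N, \tag{3.6}
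$$
$$
\int_{Q_{10}}|f(u)||Zh|\lesssim\theta^5\mathcal N. \tag{3.7}
$$

*Proof.* The integral of $\mathcal E$ over $(x_1,x_2)$ is $\frac12 1_{\{t>|x_3|\}}$. Hence $|\psi^{(\vartheta_*)}|*\mathcal E\lesssim\vartheta_*^{-2}$. The light cone has the equation $2ty_3=-|y|^2$. Within $Q_{40}$, this kernel is therefore supported where $|ty_3|\lesssim1$, a set of measure $O(\mathcal L)$. For $s\in\{2,p+1\}$, Young's inequality, (2.1) and (3.3) give
$$
\|\varphi^{(\vartheta_*)}*w\|_{L^s(Q_{19})}+\|Z\varphi^{(\vartheta_*)}*w\|_{L^s(Q_{19})}
\lesssim\theta^{-6}\mathcal L\,\mathcal N^{\frac p{p+1}}\le\theta^2\mathcal N^{1/2}.
$$
Consequently $\|ZU\|_{L^2(Q_{19})}^2\lesssim\mathcal N$ and $\|u-h_{\vartheta_*}\|_{L^2(Q_{18})}^2\lesssim\theta^4\mathcal N$. Jensen's inequality gives $\int_{Q_{16}}F(h)\lesssim\mathcal N$.

Now write
$$
v=(u-h_{\vartheta_*})+\sum_{\vartheta_*<\vartheta'\le\vartheta}(h_{\vartheta'/2}-h_{\vartheta'}).
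$$
This yields (3.4), even on $Q_{16}$, and (3.5) follows from Lemma 3.1. The first two bounds in (3.6) follow from Lemma 3.2 applied to $Z_jU$, because $\sum_{\vartheta'\le\vartheta}\vartheta'\,r/\sqrt{\vartheta'}\lesssim r\sqrt\vartheta$.

Lemma 3.2 also gives $\|Zh\|_{L^\infty(Q_{16})}^2\lesssim\theta^{-5}\mathcal N\le\theta^{25}$. Hence $\int_{Q_{16}}|Zh|^{p+1}\lesssim\theta^{50}\mathcal N$, and (3.7) follows from Hölder's inequality.

Finally, fix $(t,y_3)$. Morrey's inequality on the disc $y_1^2+y_2^2\le100$ bounds the supremum of $F(h)$ by a multiple of the integral of $F(h)+|Zh|^{p+1}$ over that disc. Integration in $(t,y_3)$ gives the last bound in (3.6). ∎

### 3.3. The interaction estimate

Let $h,v,g$ be as in Lemma 3.3, where $g=0$ is allowed, and abbreviate $F=F(u)$. In the coordinates $(t,y)$, the Minkowski form on covectors is
$$
\eta=\begin{pmatrix}-1&\omega\\ \omega&I-\omega\otimes\omega\end{pmatrix}.
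$$
We write $\mathbf v=\eta\,dv=(-v_t,\nabla v+\omega v_t)$, and define $\mathbf g,\mathbf h$ likewise. Set
$$
L=\tfrac12\big(v_t^2-|\nabla v|^2+g_t^2-|\nabla g|^2\big)-F,\qquad
\mathbb T=\mathbf v\otimes\mathbf v+\mathbf g\otimes\mathbf g+L\eta=\begin{pmatrix}\tilde e&J\\ J&\Pi\end{pmatrix}.
$$
Thus $\tilde e=\frac12|\partial v|^2+\frac12|\partial g|^2+F$. Put $\mathfrak n=|Zv|^2+|Zg|^2+F$. Since $\Box v=-f(u)$ and $\Box g=0$, direct computation gives
$$
\operatorname{Div}\mathbb T=-f(u)\,\mathbf h,\qquad |J|+|\Pi|\lesssim\sqrt{\tilde e\,\mathfrak n},\qquad \tilde e\lesssim G^2\mathfrak n. \tag{3.8}
$$
It also gives $L=\frac14\Box(v^2+g^2)+\frac12vf(u)-F$. Let
$$
L_0=\tfrac12uf(u)-F-\tfrac12hf(u)1_{\{(p+1)|h|\le|u|\}}.
$$
By Assumption 2.1 and (2.1),
$$
L=L_0+R,\qquad \tfrac12F\le L_0\lesssim F,\qquad R=\tfrac14\Box(v^2+g^2)+O(F(h)). \tag{3.9}
$$

In this subsection a prime denotes evaluation at a second point $z'$. Define
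$$
I_\vartheta[X]=\vartheta^{-2}\iint_{Q_8\times Q_8}\exp\Big(-\frac{3|z-z'|}\vartheta\Big)X(z,z')\,dz\,dz'.
$$
For nonnegative functions $X,Y$ of one point,
$$
I_\vartheta[XY']\lesssim\vartheta^{-1}[Y]_\vartheta\,\sup_t\int_{(Q_{10})_t}X. \tag{3.10}
$$

**Lemma 3.4.** We have
$$
I_\vartheta\big[|\mathbf v\wedge\mathbf v'|^2+\tilde eF'+|\partial g|^2e_\omega'\big]\lesssim\mathcal L^3G\mathcal N^2 .
$$

*Proof. Step 1: a one-dimensional identity.* Let $\chi=1$ on $Q_8$ be supported in $Q_{10}$ and be a fixed smooth function of $(t/G,y)$. Consider the covectors
$$
\zeta_0=(1,-n),\quad |n|<\tfrac14,\qquad \zeta_1=(0,\xi),\quad\tfrac12<|\xi|<2 .
$$
The first is uniformly timelike, so $\mathbb T(\zeta_0,\zeta_0)\approx\tilde e$.

Push $\chi^2\mathbb T(\zeta_a,\zeta_b)$ forward under $z\mapsto(s_0,s_1)=(\zeta_0z,\zeta_1z)$. Convolve the result with $\vartheta^{-2}\Phi(s/\vartheta)$, where $\Phi(s)=\exp(-\sqrt{1+|s|^2})$, and call it $N^{ab}$. Then $N^{00}\ge0$ and
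$$
\partial_0N^{0b}+\partial_1N^{1b}=S^b,
$$
where $S^b$ is obtained in the same way from $\mathbb T(d\chi^2,\zeta_b)-\chi^2f(u)\,\zeta_b\mathbf h$.

Differentiate $\iint\operatorname{sgn}(s_1-\bar s_1)N^{00}(s_0,\bar s_1)N^{01}(s_0,s_1)\,ds_1d\bar s_1$ in $s_0$ and integrate. With norms taken in $s_1$, we get
$$
2\int\det N\le\int\big(\|S^0\|_{1}\|N^{01}\|_{1}+\|N^{00}\|_{1}\|S^1\|_{1}\big)\,ds_0 . \tag{3.11}
$$

By (3.7) and (3.8), $\|N^{00}\|_{L^\infty L^1}\le\|S^0\|_{L^1L^1}\lesssim G\mathcal N$. In $S^1$ and $N^{11}$ we insert (3.9) into $\Pi$ and move $\Box$ onto the cutoff and the mollifier. By (3.4) and (3.7),
$$
\|S^1\|_{L^1L^1}+\vartheta\|\partial_1N^{11}\|_{L^1L^1}\lesssim\mathcal N,\qquad\text{so}\qquad \|N^{01}\|_{L^\infty L^1}\lesssim\mathcal N/\vartheta .
$$
The part of $S^0$ containing $f(u)$ is $O(\theta^5G\mathcal N)$ in $L^1L^1$. The other part of $S^0$, and also $N^{01}$, come from functions bounded by a multiple of $(\chi^2\tilde e)^{1/2}\mathfrak n^{1/2}$. By Cauchy–Schwarz they are $O(G^{1/2}\mathcal N)$ in $L^2L^1$. Thus (3.11) gives
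$$
\int\det N\lesssim G\mathcal N^2. \tag{3.12}
$$

*Step 2: positivity.* Let $\Psi=\Phi*\Phi$ and $k_\zeta(z)=\vartheta^{-2}\Psi(\zeta_0z/\vartheta,\zeta_1z/\vartheta)$. Then $k_\zeta(z)\gtrsim\vartheta^{-2}\exp(-3|z|/\vartheta)$. Writing $\mathbb T_{ab}=\mathbb T(\zeta_a,\zeta_b)$, we have
$$
2\int\det N=\iint k_\zeta(z-z')\chi^2\chi'^2\big(\mathbb T_{00}\mathbb T_{11}'+\mathbb T_{11}\mathbb T_{00}'-2\mathbb T_{01}\mathbb T_{01}'\big).
$$
Put $D=-\det(\eta(\zeta_a,\zeta_b))\approx1$. Let $\Gamma\ge0$ be $D$ times the sum of the squared lengths of the components of $dv$ and $dg$ that are $\eta$-orthogonal to $\zeta_0$ and $\zeta_1$. Both $D$ and $\Gamma$ are polynomials in $(n,\xi)$. Computing in an orthonormal basis of the plane spanned by $\zeta_0,\zeta_1$, we find that the last bracket equals
$$
\sum_{\mathbf a,\mathbf b\in\{\mathbf v,\mathbf g\}}|(\mathbf a\wedge\mathbf b')(\zeta_0,\zeta_1)|^2+L'(DL+2DF+\Gamma)+L(DL'+2DF'+\Gamma').
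$$
The last two terms contribute equally, and
$$
L'(DL+2DF+\Gamma)=L_0'(DL_0+2DF+\Gamma)+R'(DL+2DF+\Gamma)+DL_0'R .
$$

We average over $(n,\xi)$ with a fixed nonzero test function $m\ge0$. A bivector that vanishes on all our pairs $(\zeta_0,\zeta_1)$ is zero, and so is a covector that lies in all the planes they span. The averaged quadratic forms are therefore positive definite. Hence the terms without $R$ or $R'$ dominate
$$
I_\vartheta\big[|\mathbf v\wedge\mathbf v'|^2+|\mathbf g\wedge\mathbf v'|^2+\tilde eF'\big]. \tag{3.13}
$$

*Step 3: the remainder.* After exchanging $z$ and $z'$ if necessary, each remaining term has the form $\iint\bar k(z-z')\chi^2\chi'^2XR'$ with $|X|\lesssim\tilde e$. Here $\bar k=\int k_\zeta\tilde m\,dn\,d\xi$, and $\tilde m$ is $m$ times a polynomial. Fourier inversion gives
$$
\bar k(t,y)=c\int_{\mathbb R^2}\widehat\Psi(\vartheta\tau)\,\widehat{\tilde m}(\tau_0y,-\tau_1y)\exp(i\tau_0t)\,d\tau .
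$$
Differentiating, and integrating by parts in $\tau_0$, we find
$$
|\partial^j\bar k|\lesssim(\vartheta+|y|)^{-2-j}\Big(1+\frac{|t|}{\vartheta+|y|}\Big)^{-2},\qquad j\le2.
$$
We move the operator $\Box$ in $R'$ onto $\chi'^2\bar k$, and split dyadically according to $\vartheta+|y-y'|\approx r$. By (3.5) and (3.6), the remainder is bounded by a multiple of
$$
G\mathcal N\sum_{\vartheta\le r\lesssim1}\big(r^{-3}[v^2+g^2]_r+r^{-1}[F(h)]_r\big)\lesssim\mathcal L^3G\mathcal N^2 .
$$
Together with (3.12), this bounds (3.13). To finish, we use the pointwise inequality
$$
|\partial g|^2e_\omega'\lesssim|\mathbf g\wedge\mathbf v'|^2+\tilde eF'+|Zg|^2\tilde e'+\tilde e\,|Zh'|^2
$$
and apply (3.10) and (3.6) to its last two terms. ∎

From here on we take $h=h_\theta$, $v=u-h$ and $g=0$. We also need the interaction with the removed wave $h$. Let
$$
I[X]=\theta^{-2}\iint_{Q_4\times Q_4}\exp\Big(-\frac{4|z-z'|}\theta\Big)X\,dz\,dz'.
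$$

**Lemma 3.5.** We have $I\big[|\mathbf v\wedge\mathbf v'|^2+\tilde eF'+|\partial h|^2e_\omega'\big]\lesssim\mathcal L^4G\mathcal N^2$.

*Proof.* Only the last term is new. With the scale $\vartheta_1\in(\frac12,1]$, write
$$
h=h_{\vartheta_1}+\sum_{\theta<\vartheta\le\vartheta_1}(h_{\vartheta/2}-h_\vartheta).
$$
Let $a$ be one of these $O(\mathcal L)$ terms, and let $\vartheta$ be its scale. Let $a_\gamma$, $|\gamma|\le2$, be its derivatives with respect to $\vartheta\partial_+,\vartheta\partial_1,\vartheta\partial_2$. Then
$$
I_\vartheta[|\partial a_\gamma|^2e_\omega']\lesssim\mathcal L^3G\mathcal N^2 .
$$
For the differences this is Lemma 3.4, since each $a_\gamma$ is a sum of waves of scale $\vartheta$. For $h_{\vartheta_1}$ it follows from (3.10) and Lemma 3.1.

Sobolev's inequality in the three variables $(t,y_1,y_2)$ gives
$$
|\partial a(z)|^2\lesssim\vartheta^{-3}\sum_\gamma\int_{|s|\le\vartheta}|\partial a_\gamma(z+(s,0))|^2\,ds .
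$$
We insert this into $I$ and integrate the kernel in $s$. The result is
$$
I[|\partial a|^2e_\omega']\lesssim\frac\theta\vartheta\sum_\gamma I_\vartheta[|\partial a_\gamma|^2e_\omega'].
$$
Cauchy–Schwarz and summation over $\vartheta$ complete the proof. ∎

### 3.4. Covering by thinner tubes

Let $\chi$ now be a fixed cutoff in $(t/G,y)$, equal to $1$ on $Q_3$ and supported in $Q_4$. With $\phi(z)=\exp(-5\sqrt{1+|z|^2})$, define
$$
\langle X\rangle=\theta^{-1}\phi(\cdot/\theta)*(\chi X),\qquad
\mathfrak r=\theta^{-1}\phi(\cdot/\theta)*\Big(1_{Q_4}\big(F(h)+\theta^{-2}v^2+|Zh|^2\big)\Big).
$$
These averages satisfy $|\partial\langle X\rangle|\lesssim\theta^{-1}\langle|X|\rangle$, and $\int\langle X\rangle\langle Y\rangle\lesssim\theta^4I[XY']$ for $X,Y\ge0$. We introduce a density and a velocity by
$$
\rho_1=\tfrac12\langle|\partial h|^2\rangle+\theta G\mathcal N,\qquad \rho=\langle\tilde e\rangle+\rho_1,\qquad V=\langle J\rangle/\rho,\qquad b=\omega+V .
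$$
Then $|V|\le2$ and $\rho\lesssim G\mathcal N$. By (3.9),
$$
|\langle L\rangle|+\theta|\partial\langle L\rangle|\lesssim\min\{\langle F\rangle+\mathfrak r,\rho\}. \tag{3.14}
$$

For a constant vector $b=\omega+V$, put $W_b=\nabla v+bv_t$. Then
$$
\begin{aligned}
J_b&:=J-V\tilde e=-v_tW_b+bL,\\
\Pi_b&:=\Pi-V\otimes J-J\otimes V+\tilde e\,V\otimes V=W_b\otimes W_b+L(I-b\otimes b).
\end{aligned} \tag{3.15}
$$
Inside an average, $b$ is always frozen at the point of evaluation. We define $\sigma$ by
$$
\rho\sigma=\langle|W_b|^2+F\rangle+\mathfrak r+|V|^2\rho_1+\theta^2(G^{-2}+|V|^2)\rho .
$$

**Lemma 3.6.** The following hold.

(a) $\int_{Q_2}\rho^2\sigma\lesssim\theta^4\mathcal L^4G\mathcal N^2$.

(b) Everywhere, $|\partial\log\rho|+|\partial\log\sigma|\lesssim\theta^{-1}$ and $\theta|\partial V|+\big||b|-1\big|\lesssim\sqrt\sigma$.

(c) Let $\mathcal D=\partial_++V\cdot\nabla$. There is a function $\mathfrak e(t)\ge0$ with $\int\mathfrak e\lesssim\theta^2/G$ such that, on $Q_2$,
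$$
|\mathcal D\log\rho|\lesssim\sqrt\sigma/\theta+G\mathfrak e,\qquad |\mathcal DV|\lesssim\sigma/\theta+\mathfrak e .
$$

*Proof.* (a) The vector $V$ minimizes $\bar V\mapsto\operatorname{tr}\langle\Pi_{\omega+\bar V}\rangle+|\bar V|^2\rho_1$. By (3.14) and (3.15), for $|\bar V|\lesssim1$ this function equals
$$
\langle|W_\omega+\bar Vv_t|^2\rangle+|\bar V|^2\rho_1+O(\langle F\rangle+\mathfrak r).
$$
If $\langle v_t^2\rangle\ge\rho/4$, we compare with $\bar V=-\langle v_tW_\omega\rangle/\langle v_t^2\rangle$. Otherwise the identity $\rho=\langle v_t^2\rangle-\langle L\rangle+\rho_1$ gives $\rho\lesssim\rho_1+\langle F\rangle+\mathfrak r$, and we compare with $\bar V=0$. In both cases,
$$
\begin{aligned}
\rho^2\sigma\lesssim{}&\big(\langle v_t^2\rangle\langle|W_\omega|^2\rangle-|\langle v_tW_\omega\rangle|^2\big)+\langle\tilde e\rangle\langle F\rangle+\rho_1\langle e_\omega\rangle\\
&+\rho\,\mathfrak r+\theta^2G^{-2}\rho^2+\theta^2\rho\langle\mathfrak n\rangle .
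\end{aligned}
$$
The first term is the double average of $\frac12|v_tW_\omega'-v_t'W_\omega|^2\le|\mathbf v\wedge\mathbf v'|^2$. Apart from the constant $\theta G\mathcal N$ in $\rho_1$, the first line is therefore bounded by Lemma 3.5, and $\rho\mathfrak r$ by (3.10) and (3.6). All other contributions are bounded using
$$
\rho\lesssim G\mathcal N,\qquad \int\big(\langle\mathfrak n+e_\omega\rangle+\mathfrak r\big)\lesssim\theta^3\mathcal N,\qquad \int(\rho-\theta G\mathcal N)\lesssim\theta^3G^2\mathcal N .
$$

(b) Fix a point with velocity $V_0$, and let $b_0=\omega+V_0$. Then
$$
\rho(V-V_0)=\langle J_{b_0}\rangle-V_0\rho_1. \tag{3.16}
$$
Differentiating at that point and using (3.14) and (3.15) gives $|\partial V|\lesssim\sqrt\sigma/\theta$. The bounds on $\partial\rho$ and $\partial\sigma$ then follow from the definitions.

Next, average the identity $(1-|b|^2)v_t^2=2L+2F-2v_t\,b\cdot W_b+|W_b|^2$. This gives $\big||b|-1\big|\langle v_t^2\rangle\lesssim\rho\sqrt\sigma$. The remaining parts of $\rho$ satisfy $|\langle L\rangle|\lesssim\rho\sqrt\sigma$ and $\big||b|-1\big|\rho_1\le|V|\rho_1\le\rho\sqrt\sigma$.

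(c) Let $J^h=-h_t\nabla h-\frac12\omega|\partial h|^2$, so that $|J^h|\lesssim|\partial h||Zh|$. Averaging the conservation laws gives
$$
\partial_+\langle\tilde e\rangle+\operatorname{div}\langle J\rangle=s_0,\qquad
\partial_+\rho_1+\operatorname{div}\langle J^h\rangle=s_1,\qquad
\partial_+\langle J\rangle+\operatorname{div}\langle\Pi\rangle=s .
$$
The sources come from $f(u)\mathbf h$ and from derivatives of $\chi$. As in Step 1 of Lemma 3.4, we have $\int\sup_y(|s|+|\operatorname{div}\langle\Pi\rangle|)\,dt\lesssim\mathcal N/\theta$. Hence $|\langle J\rangle|\lesssim\mathcal N/\theta$, and $|V|\lesssim\theta^{-2}/G$.

On $Q_2$, the cutoff terms carry a factor $\exp(-1/\theta)$. By (3.7), the function
$$
\mathfrak s(t)=\sup_{(Q_2)_t}\big(|s|+G^{-1}|s_0|+G^{-1}|s_1|\big)
$$
therefore has integral $O(\theta^5\mathcal N)$. Finally, (3.16) and the conservation laws give
$$
\begin{aligned}
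\mathcal D\rho&=-\rho\operatorname{div}V-\operatorname{div}\langle J^h\rangle+s_0+s_1,\\
\rho\,\mathcal DV&=-\operatorname{div}\langle\Pi_b\rangle+s-V\big(V\cdot\nabla\rho_1-\operatorname{div}\langle J^h\rangle+s_0+s_1\big),
\end{aligned}
$$
where $b$ is not differentiated. Since $\rho\ge\theta G\mathcal N$, the claim holds with $\mathfrak e=\theta^{-3}\mathfrak s/(G\mathcal N)$. ∎

**Theorem 3.7.** Under (3.3), the tube $B$ is covered by finitely many tubes $B_i$ of radius $\theta$ such that $20B_i\subset2B$ and
$$
\sum_i\mathcal M(B_i)\lesssim\mathcal L^5\mathcal M(B).
$$

*Proof. Step 1: a segment through each point.* Fix a small constant $c_0$. For $z\in B$, let $\gamma_z(\tau)=z+\tau(1,V(z))$. Define $\lambda=\lambda(z)$ by
$$
\lambda\int_{-\lambda}^\lambda\sigma(\gamma_z(\tau))\,d\tau=c_0\theta^2 . \tag{3.17}
$$
Then $\lambda\le\sqrt{c_0}\,G$ and $\int_{-\lambda}^\lambda\sqrt\sigma\le\sqrt{2c_0}\,\theta$. We claim that, for $|\tau|\le\lambda$,
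$$
\gamma_z(\tau)\in Q_{3/2},\qquad |V(\gamma_z(\tau))-V(z)|\le\theta/\lambda,\qquad \rho(\gamma_z(\tau))\approx\rho(z). \tag{3.18}
$$
Suppose the middle bound holds between $0$ and $\tau$. Since $\theta|V|\le\sqrt\sigma$, we get $|\tau||V(z)|\le\sqrt{2c_0}+\theta$, which gives the first assertion. Along the segment, $\frac d{d\tau}=\mathcal D+(V(z)-V)\cdot\nabla$. By Lemma 3.6, $\log\rho$ changes by $O(1)$, and $V$ changes by $O(\sqrt{c_0}+\theta)\,\theta/\lambda$. For small $c_0$ and $\theta_0$ this improves the middle bound, and (3.18) follows by continuity.

*Step 2: the tube at $z$.* At some point of the segment, $\sigma\le\theta^2/\lambda^2$. By Lemma 3.6(b) and (3.18), there is a unit vector $\omega_z$ with $|\omega_z-b|\lesssim\theta/\lambda$ on the whole segment.

Let $B_z$ have centre $z$, direction $\omega_z$, radius $\theta$ and length $\ell_z=\max\{\theta,\lambda/20\}$. Then $20B_z$ lies within $O(\theta)$ of the segment, and hence in $Q_2$. Since $u=v+h$, on the segment we have
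$$
\langle e\rangle\lesssim\rho,\qquad \langle e_{\omega_z}\rangle\lesssim\rho\,(\sigma+\theta^2/\lambda^2).
$$
Thus $\mathcal N(B_z)\lesssim\rho(z)/\ell_z$. When $\lambda<20\theta$, this follows simply from $e_{\omega_z}\le2e$.

Let $B_z^*$ be the $\theta$-neighbourhood of the segment. By (3.17), (3.18) and Lemma 3.6(b), $\int_{B_z^*}\rho^2\sigma\gtrsim\theta^5\rho(z)^2/\ell_z$. Therefore
$$
\mathcal M(B_z)\lesssim\frac{\theta\rho(z)^2}{\ell_z}\lesssim\theta^{-4}\int_{B_z^*}\rho^2\sigma. \tag{3.19}
$$

*Step 3: selection.* Divide $B$ into the $O(\mathcal L)$ classes $\{l\le\ell_z<2l\}$, where $l=2^j\theta$. In each class, successively choose points $z_i$ outside the tubes already chosen in that class. These points are $\theta/3$-separated, so the process ends with a finite cover. We show that the sets $B^*_{z_i}$ of one class have bounded overlap. This is clear for $l=\theta$, so let $l\ge2\theta$.

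If $z_*\in B_{z_i}^*$, then the $i$-th segment continues for a time at least $l$ from a point near $z_*$, either forwards or backwards. Take two segments that continue in the same time direction, and let $\varkappa=|V(z_i)-V(z_j)|$. They stay within $O(\theta)$ of each other for a time $\tau_0=\min\{l,\theta/\varkappa\}$. During this time, Lemma 3.6(b) and (3.18) give $\varkappa\lesssim\sqrt\sigma+\theta/l$. Squaring and integrating yields $\varkappa^2\tau_0\lesssim\theta^2/l$, and hence $\varkappa\lesssim\theta/l$.

All these tubes therefore have directions within $O(\theta/l)$ of each other. Apply the affine map that takes one of them to a unit cylinder. Their centres then lie in a bounded set, and each tube contains a ball of fixed radius about its centre. By the selection rule, their number is bounded.

Summing (3.19) and using Lemma 3.6(a) proves the theorem, since $\mathcal M(B)=G\mathcal N^2$. ∎

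## 4. Regularity of Weak Solutions

We fix
$$
\kappa=\frac{8-p}{10},\qquad \delta=\frac\kappa{110},\qquad \mathcal R=[-2,2]\times\overline{\mathbb B}_2 .
$$

### 4.1. Selection of a good time

**Lemma 4.1.** Let Assumption 2.1 hold with $F(1)=1/(p+1)$, and let $\sup_{|t|\le3}\int_{\mathbb B_3}e\le\varepsilon$. There are a constant $A_0=A_0(p)$ and a set of times of measure $O(\varepsilon^2)$ with the following property. For every $t_*$ outside this set, every backward cone $C$, every $r>0$ and every dyadic $A\ge A_0$,
$$
\int_{C\cap\mathcal R\cap\{|t-t_*|\le r\}}|f(u)|\,1_{\{A\le|u|<2A\}}\lesssim A^\kappa\big(A^{\frac{p-7}2}r+A^{-3}\big). \tag{4.1}
$$

*Proof. Step 1: iteration.* Let $K_0=K_0(p)$ be small, and put $K_{n+1}=K_n^{1+\delta}$. Cover $\mathcal R$ by a family $\mathcal B_0$ of $O(K_0^{-4})$ tubes with radius and length $K_0$.

Call $B\in\mathcal B_n$ *good* if $K_n^{1-\alpha}\mathcal N(B)\le K_n^{30\delta}$, and *bad* otherwise. Rescaling to radius one multiplies $\mathcal N$ by $K_n^{1-\alpha}$. A good tube therefore satisfies (3.3) with $\theta=K_n^\delta$ and $G\le1/K_n$. Let $\mathcal B_{n+1}$ consist of the covers of the good tubes given by Theorem 3.7. For small $K_0$, the loss in that theorem is at most $\theta^{-\delta}$. Hence
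$$
\sum_{B\in\mathcal B_n}\mathcal M(B)\lesssim\varepsilon^2K_n^{-\delta}. \tag{4.2}
$$
A bad tube in $\mathcal B_n$ has length $\ell_B\le K_n^{1-2\alpha-60\delta}\mathcal M(B)$. Since $1-2\alpha>61\delta$, the lengths of all bad tubes sum to $O(\varepsilon^2)$.

*Step 2: the exceptional times.* For dyadic $A\ge1$, put $R_A=A/\sqrt{F(A)}$. Then $A^{-(p-1)/2}\le R_A\lesssim1/A$. Choose $A_0$ so that $R_A\le K_0$ for $A\ge A_0$. Let $n=n(A)$ be the largest index with $K_n\ge R_A$. Then $K_n^{-\delta}\le A^{4\delta}$ and $K_n\le A^{4\delta}R_A$.

Define a measure on the time axis by
$$
\nu_A(X)=K_n^{-1}\sum_{B\in\mathcal B_n}\int_X\mu_B\,dt+\sum_{j<n}\ \sum_{B\in\mathcal B_j\text{ bad},\ t_B\in X}\mathcal M(B).
$$
By (3.1) and (4.2), its total mass is $O(\varepsilon^2A^{4\delta})$. We apply the weak type maximal inequality and sum over $A$. Outside a set of measure $O(\varepsilon^2)$, every $t_*$ then satisfies
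$$
\nu_A([t_*-r,t_*+r])\le A^{5\delta}r\ \text{ for all }A\text{ and }r,\qquad |t_*-t_B|\ge2\ell_B\ \text{ for all bad }B. \tag{4.3}
$$

*Step 3: the estimate.* The set $\mathcal R$ is covered by $\mathcal B_n$ together with the bad tubes of earlier generations. By (3.2) and (4.3), the tubes of $\mathcal B_n$ contribute to (4.1) at most a multiple of
$$
\frac{F(A)}{A^5}K_nA^{5\delta}(r+K_n)\le A^{13\delta}\Big(\frac r{R_AA^3}+A^{-3}\Big)\le A^{13\delta}\big(A^{\frac{p-7}2}r+A^{-3}\big).
$$
By (3.1), a bad tube of radius $K\ge R_A$ contributes at most a multiple of
$$
\frac{\ell_B\mathcal N(B)}A=\frac{\mathcal M(B)}{AK\mathcal N(B)}\le\frac{\mathcal M(B)}{AK^{\alpha+30\delta}}\le A^{\frac{p-7}2+105\delta}\mathcal M(B).
$$
If such a tube meets $\{|t-t_*|\le r\}$, then $|t_B-t_*|\le2r$ by (4.3). The weights $\mathcal M(B)$ of these tubes therefore sum to at most $2A^{5\delta}r$. This proves (4.1). ∎

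### 4.2. An $\varepsilon$-regularity theorem

**Theorem 4.2.** There are constants $\varepsilon_0,C_0>0$, depending only on $p$, with the following property. Let Assumption 2.1 hold with $F(1)=1/(p+1)$. Suppose that $\sup_{|t|\le3}\int_{\mathbb B_3}e\le\varepsilon_0$, and that
$$
\Big|u(t,x)+\frac1{4\pi}\int_{C\cap\{|x-x'|\le1\}}\frac{f(u)}{|x-x'|}\Big|\le1\qquad\text{for }|t|\le1,\ |x|\le1, \tag{4.4}
$$
where $C$ has vertex $(t,x)$. Then $|u(0,0)|\le C_0$.

*Proof.* Let $d_0\le1$ be a constant to be fixed below. If $\varepsilon_0$ is small in terms of $d_0$, Lemma 4.1 provides a time $t_*\in[-d_0,-d_0/2]$ satisfying (4.1). We claim that
$$
|u(t,x)|<(t-t_*)^{-1/3}\qquad\text{for }t_*<t\le0,\ |x|\le-t .
$$
This gives the theorem with $C_0=(d_0/2)^{-1/3}$.

Suppose the claim fails. Since $u$ is continuous, there is an earliest point $(t,x)$ where equality holds. Put $d=t-t_*$ and $H=d^{-1/3}=|u(t,x)|$. On the cone $C$ of this point, $|u|\le2H$ for $|x-x'|\le d/2$.

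Let $\mathcal K_A$ be the integral of $|f(u)|1_{\{A\le|u|<2A\}}/|x-x'|$ over $C\cap\{|x-x'|\le1\}$. We sum (4.1) over dyadic radii. For $0<r\le1$, the part of $\mathcal K_A$ with $|x-x'|\ge r$ is then at most a multiple of
$$
A^\kappa\Big(A^{\frac{p-7}2}\Big(\log\frac2r+\frac dr\Big)+\frac1{A^3r}\Big). \tag{4.5}
$$
Recall that $p-7=1-10\kappa$ and $0<\kappa<\frac13$.

First let $A_0\le A\le2H$, so that $d\le8A^{-3}$. Take $r=A^{-(p-1)/2-\kappa}$. The part with $|x-x'|\le r$ is $O(A^pr^2)$. Together with (4.5), this gives
$$
\mathcal K_A\lesssim A^{1-2\kappa}+A^{1-8\kappa}+A^{\frac12-3\kappa}\lesssim A^{1-2\kappa}.
$$

Next let $A>2H$ and $A\ge A_0$. Only $|x-x'|\ge d/2$ contributes. We use (4.5) with $r=d/2$, and also (2.2) with $|f(u)|\lesssim F(u)/A$. This gives
$$
\mathcal K_A\lesssim\min\{A^{(1-\kappa)/2},\,H^3/A\}.
$$
Splitting at $A=H^{2+\kappa}$, we see that these terms sum to $O(H^{1-\kappa/2})$.

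Values $|u|<2A_0$ contribute $O(1)$. Thus (4.4) yields $H\lesssim H^{1-\kappa/2}$, with a constant independent of $d_0$. Since $H\ge d_0^{-1/3}$, this is impossible for small $d_0$. ∎

### 4.3. Partial and eventual regularity

For a Strauss solution $u$, let $S$ be the set of points in $(0,\infty)\times\mathbb R^3$ that have no neighbourhood on which $u$ is essentially bounded.

**Theorem 4.3.** Let $5<p<8$, and let $u$ be a Strauss solution of (W). There is a time $T<\infty$, depending only on $p$ and the data, such that the following hold.

1. The set $S$ is a compact subset of $(0,T]\times\mathbb R^3$, and $u$ is continuous outside $S$.
2. For every $t>0$ we have $\mathcal H^\alpha(S_t)\lesssim E$. Moreover, $\mathcal H^{1+\alpha}(S)\lesssim ET$.
3. For $t\ge T$ we have $\|u(t)\|_\infty\lesssim t^{-\beta}$.
4. There is a free wave $u_+$ of finite energy with $\|\partial(u-u_+)(t)\|_2=O(t^{-\alpha})$ as $t\to\infty$.

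*Proof. Step 1: a scaled criterion.* Let $e^k$ be the energy density of $u^k$. Fix $z_0=(t_0,x_0)$ and $0<r\le t_0/3$, and set
$$
\Theta_k(s)=s^{-\alpha}\int_{\mathbb B_{8s}(x_0)}e^k(t_0)\le Es^{-\alpha}.
$$
Let $C$ have vertex $(t,x)$, where $|t-t_0|\le2r$ and $|x-x_0|\le2r$. For $s\ge r$, Hölder's inequality, (2.1) and (2.2) give
$$
\int_{C\cap\{s\le|x-x'|\le2s\}}\frac{|f_k(u^k)|}{|x-x'|}\lesssim s^{-\beta}\,\Theta_k(s)^{\frac p{p+1}} .
$$
Suppose that $k\ge r^{-\beta}$ and
$$
r^\beta\sup_{t\ge t_0/3}\|u_{\rm lin}(t)\|_\infty+\sum_{j\ge0}2^{-j\beta}\,\Theta_k(2^jr)^{\frac p{p+1}}\le\varepsilon_1, \tag{4.6}
$$
where $\varepsilon_1=\varepsilon_1(p)$ is small. By (2.2) and (2.3), Theorem 4.2 then applies to $r^\beta u^k(z_1+r\,\cdot)$ whenever $|z_1-z_0|\le r$. Hence $|u^k|\le C_0r^{-\beta}$ on $\mathbb B_r(z_0)$. If (4.6) holds for infinitely many $k$ in the sequence defining $u$, the same bound holds for $u$.

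*Step 2: large times.* Take $r=t_0/3$. Since $\Theta_k(s)\le Es^{-\alpha}$ and $\beta<1$, condition (4.6) holds for all $k$ once $t_0\ge T$. This proves assertion 3. The set $S$ is then compact, because $u$ is classical for small times and propagates at finite speed.

For $t\ge T$,
$$
\big\||u|^{p}\big\|_2\le\|u\|_\infty^{p-3}\|u\|_6^3\lesssim E^{3/2}t^{-1-\alpha}.
$$
Duhamel's formula now gives assertion 4.

*Step 3: the size of $S$.* We use the standard density theorem: if $m$ is a Radon measure and $\limsup_{s\to0}s^{-a}m(\overline{\mathbb B}_s(x))\ge c>0$ on a Borel set $X$, then $\mathcal H^a(X)\lesssim c^{-1}m(X)$.

Fix $t_0$, and pass to a further subsequence with $e^k(t_0)\,dx\rightharpoonup m$. Then
$$
\limsup_k\Theta_k(s)\le s^{-\alpha}m(\overline{\mathbb B}_{8s}(x_0)).
$$
If the upper $\alpha$-density of $m$ at $x_0$ is below a small constant, then (4.6) holds for some small $r$ and all large $k$. Thus $x_0\notin S_{t_0}$. The density theorem gives $\mathcal H^\alpha(S_{t_0})\lesssim E$.

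By (2.2) we also have $\Theta_k(s)\lesssim s^{-1-\alpha}\int_{\mathbb B_{10s}(z_0)}e^k\,dx\,dt$. The same argument, applied to a weak limit of $e^k\,dx\,dt$, gives $\mathcal H^{1+\alpha}(S)\lesssim ET$.

*Step 4: continuity.* For almost every vertex, $u$ satisfies Kirchhoff's formula and, by Fatou's lemma, $\int_C|u|^{p+1}\lesssim E$. Suppose that $|u|\le A_1$ on $\mathbb B_{3r}(z_0)$.

For $A\ge A_1$, let $g_A$ be $|u|^{p-1}u$ truncated at the values $\pm A^p$. On $\mathbb B_r(z_0)$, replacing the nonlinearity by $g_A$ changes the Kirchhoff integral by $O(E/(Ar))$.

The function $g_A$ is bounded, and $\partial_tg_A\in L^2_{\rm loc}$. Its trace on a cone therefore depends continuously in $L^2_{\rm loc}$ on the vertex. Since $1/|x|\in L^2_{\rm loc}(\mathbb R^3)$, the Kirchhoff integral of $g_A$ is continuous. Letting $A\to\infty$ shows that $u$ agrees almost everywhere on $\mathbb B_r(z_0)$ with a uniform limit of continuous functions. ∎

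**Remark 4.4.** If the classical solution of (W) blows up at a time $t_1$, its blowup set is contained in $S_{t_1}$. It therefore has finite $\mathcal H^\alpha$ measure. For the septic equation, its dimension is at most $1/3$.

## Appendix A. Proof of Lemma 3.2

*Step 1: free waves.* Let $M\ge1$, and let $\hat a$ be supported in $\{|\xi|\le2M\}$. We first show that
$$
\int_{|t|\le10G}\sup_{x_0}\int_{\mathbb B_r(x_0)}|\exp(\pm it|\nabla|)a|^2\,dx\,dt\lesssim r^2M\mathcal L\,\|a\|_2^2. \tag{A.1}
$$
Choose a real even test function $\Phi$ on $\mathbb R^3$ with $\widehat\Phi\ge\frac12$ on $\{|\xi|\le2\}$, and put $\Phi_M=M^3\Phi(M\cdot)$. For a measurable path $x(t)$, consider the operator
$$
\mathcal T(a_+,a_-)=1_{\mathbb B_r(x(t))}\,\Phi_M*\big(\exp(it|\nabla|)a_++\exp(-it|\nabla|)a_-\big).
$$
Between times $s$ and $t$, the kernel of $\mathcal T\mathcal T^*$ is $2\cos((t-s)|\nabla|)(\Phi_M*\Phi_M)$, restricted to two balls of radius $r$. By Kirchhoff's formula, this kernel is $O(M^2/|t-s|)$ and is supported in a spherical shell of thickness $O(1/M)$. Such a shell meets a ball of radius $r$ in a set of volume $O(r^2/M)$.

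Schur's test and Plancherel's theorem bound the fixed-time operator norm by a multiple of $\min\{1,r^2M/|t-s|\}$. Its integral over $|t-s|\le20G$ is $O(r^2M\mathcal L)$, because $r\ge\theta$. Dividing $\hat a$ by $\widehat{\Phi_M}$ gives (A.1).

*Step 2: localization.* Let $\chi$ be a fixed cutoff in $(t/G,y)$, equal to $1$ on $Q_{17}$ and supported in $Q_{18}$. On $Q_{16}$ we may replace $g$ by $\chi g$. The expression for $\Box$ in Section 3.2 shows that
$$
\Box(\chi g)=\sum_jZ_j(c_jg)+cg,
$$
with bounded coefficients supported in $Q_{18}$.

Let $(\tau,\xi)$ be dual to $(t,x)$, and put $\Xi=1+|\tau+\xi_3|+|\xi_1|+|\xi_2|+|\xi_3|/G$. Then
$$
Y=\big(1+|\tau^2-|\xi|^2|/\Xi\big)|\widehat{\chi g}|\qquad\text{satisfies}\qquad\|Y\|_2\lesssim\|g\|_{L^2(Q_{18})}.
$$
Split frequency space according to the sign of $\tau$ and the dyadic size $M\le1+|\tau|+|\xi|<2M$. Put $\lambda=|\tau|-|\xi|$. We have $M\lesssim G\,\Xi$ and $|\widehat{\psi^{(\vartheta)}}|\lesssim(1+\vartheta\Xi)^{-5}$. On each piece, the Fourier transform of $\psi^{(\vartheta)}*(\chi g)$ is therefore bounded by a multiple of
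$$
(1+\vartheta M|\lambda|)^{-1}(1+\vartheta M/G)^{-1}(1+\vartheta\Xi)^{-3}\,Y. \tag{A.2}
$$

Each piece has the form $\int\exp(\pm it(\lambda+|\nabla|))a_\lambda\,d\lambda$, with $\hat a_\lambda$ supported in $\{|\xi|\le2M\}$. By (A.2) and Cauchy–Schwarz,
$$
\int\|a_\lambda\|_2\,d\lambda\lesssim(\vartheta M)^{-1/2}(1+\vartheta M/G)^{-1}\|Y\|_2 .
$$
We apply (A.1) and Minkowski's inequality, and use $\sum_M(1+\vartheta M/G)^{-1}\lesssim\mathcal L$. This gives the first estimate of the lemma.

By Cauchy–Schwarz again, the integral of (A.2) over one piece is $O\big(\vartheta^{-3/2}(1+\vartheta M/G)^{-1}\|Y\|_2\big)$. Summation over $M$ gives the second estimate. ∎
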